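\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem*{KM}{Theorem}
\renewcommand{\P}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Spec}{Spec}

\title[A short proof of strong rational connectedness]
{A short proof that the smooth locus of a log del Pezzo surface
is strongly rationally connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Keel and McKernan proved that the smooth locus of a log del Pezzo surface is
rationally connected. Starting from their theorem, Chenyang Xu proved that it
is strongly rationally connected, using the minimal model program and twisted
stable maps to stacks. We replace his argument by a short computation with
power series in two variables. The computation proves more: in characteristic
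zero, every smooth rationally connected variety, proper or not, is strongly
rationally connected.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic zero. Varieties are
integral, separated and of finite type over $k$. Let $U$ be a smooth variety of
positive dimension, not necessarily proper. A morphism $g\colon\P^1\to U$ is
\emph{very free} if $g^*T_U$ is ample.

The variety $U$ is \emph{rationally connected} if two general points lie on a
complete rational curve in $U$. Precisely, there are a variety $M$ and a
morphism $G\colon M\times\P^1\to U$ such that
\[
 e\colon M\to U\times U,\qquad e(m)=\bigl(G(m,0),G(m,\infty)\bigr),
\]
is dominant. This is equivalent to the existence of one very free curve
\cite[IV.3.7]{Ko}. The variety $U$ is \emph{strongly rationally connected} if
\emph{every} point of $U(k)$ lies on a very free curve $\P^1\to U$.

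A \emph{log del Pezzo surface} is a projective klt surface pair $(S,\Delta)$
with $-(K_S+\Delta)$ ample. We give a new proof of the following theorem, which
was conjectured by Hassett and Tschinkel \cite{HT}.

\begin{thm}[{C.~Xu \cite[Theorem 1.4]{Xu}}]\label{A}
The smooth locus $S^{sm}$ of a log del Pezzo surface $(S,\Delta)$ is strongly
rationally connected.
\end{thm}

\subsection*{Previous work}
Both the conjecture and Xu's proof start from the following statement about
general points.

\begin{KM}[{Keel--McKernan \cite[1.6]{KM}}]
The smooth locus of a log del Pezzo surface $(S,\Delta)$ is rationally
connected.
\end{KM}

The problem is to pass from general points to all points. For smooth proper
varieties this was done by Koll\'ar, Miyaoka and Mori \cite{KMM}. Their argument
uses properness, since a limit of complete curves in $U$ may otherwise leave
$U$. Koll\'ar asked whether the conclusion holds without properness
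\cite[IV.3.9.5]{Ko}. Special cases of Theorem~\ref{A} were proved by Hassett
and Tschinkel \cite{HT} and by Knecht \cite{Kn}. Chen and Shokurov \cite{CS}
treated smooth loci of complete toric varieties.

To my knowledge, Xu's is the only earlier proof of Theorem~\ref{A}. It has two
parts. First, a variant of the minimal model program, with a further use of the
Keel--McKernan theorem, shows that at most finitely many points of $S^{sm}$ lie
on no very free curve. Second, these points are reached by degenerating curves
on the smooth Deligne--Mumford stack attached to $S$. This part uses the
properness of the Abramovich--Vistoli moduli stack of twisted stable maps,
Olsson's deformation theory, and a smoothing theorem for twisted combs with
reducible handle.

\subsection*{What is new}
We answer Koll\'ar's question in characteristic zero by an elementary argument.
I have not found the following statement in the literature, even for surfaces.

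\begin{thm}\label{B}
Every smooth rationally connected variety $U$ of positive dimension over $k$ is
strongly rationally connected.
\end{thm}

\begin{proof}[Proof of Theorem \ref{A}]
By Keel--McKernan, Theorem~\ref{B} applies to $U=S^{sm}$.
\end{proof}

Thus we keep Xu's starting point, the Keel--McKernan theorem, which we do not
reprove, and we replace everything after it (Sections 2--4 of \cite{Xu}). The
proof of Theorem~\ref{B} uses no compactification, minimal model program,
stacks, stable maps or combs. It does not use the proper case either. Apart from
basic facts such as generic smoothness, it needs two classical theorems on power
series over an algebraically closed field $L$ of characteristic zero.
\begin{itemize}
\item \emph{Newton--Puiseux} \cite[IV, \S2]{Se}. Every finite extension of
$L((t))$ has the form $L((w))$ with $w^r=t$.
\item \emph{Weierstrass preparation} \cite[IV, \S9]{La}. An element of
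$L[[w,s]]$ that is not divisible by $s$ is a unit times a monic polynomial in
$L[[s]][w]$.
\end{itemize}

\subsection*{The idea}
Fix $y\in U(k)$. It is easy to join the generic point of $U$, by a rational
curve with coordinate $s$, to a point that tends to $y$ as a parameter $w$ tends
to $0$. At $w=0$ this curve may break and leave $U$. Instead of studying that
limit, we \emph{exchange the roles of the two variables}: we regard $s$ as a
small constant and $w$ as the coordinate. After a rescaling, this gives a disc in
$U$ centred at $y$ whose boundary is nearly constant. We correct the disc, order
by order in $s$, until its expansion on the boundary has no positive powers of
$w$. It then extends over $w=\infty$ and closes up to a rational curve through
$y$.

The use of rational curves over a Laurent series field to change a curve at one
point comes from work of Hassett and of Roth and Starr on weak approximation
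\cite[\S1]{RS}. Related analytic gluing constructions, for compact targets or
fibres, appear in \cite{Go,DGX}. Steps 2 and 3 below are elementary forms of the
factorization and intersection arguments of formal patching; compare Harbater
and Hartmann \cite{HH}. No result of these papers is used.

\section{Proof of Theorem \ref{B}}

Fix $y\in U(k)$ and an affine neighbourhood $\Spec k[a_1,\dots,a_n]$ of $y$,
with generators chosen so that $a_i(y)=0$. Let $F=k(U)$, let $L$ be an algebraic
closure of $F$, and let $\eta\in U(L)$ be the point given by the inclusion
$F\subset L$. Put
\[
 R=L((w))[[s]],\qquad R_+=L[[w]][[s]],\qquad R_-=L[w^{-1}][[s]],\qquad
 K=L((s)).
\]
So $R_+$ (respectively $R_-$) is the subring of $R$ consisting of the series
with no negative (respectively no positive) powers of $w$. These rings, and the
rational function fields $L((w))(s)$ and $K(w)$, all lie in the field $R[1/s]$.
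All morphisms are over $k$.

\subsection*{Step 1. A rational curve with coordinate $s$}
\emph{There is a morphism $h\colon\P^1_{L((w))}\to U$ such that $h(0)=\eta$ and,
for some $d\ge0$ and all $i$,}
\begin{equation}\label{eq:y}
 h^*a_i=p_i/q_i\qquad\text{with}\qquad p_i\in wR_+,\quad q_i\in s^d+wR_+ .
\end{equation}

The image of $e\colon M\to U\times U$ contains a dense open set $W$. Choose an
integral curve $C\subset U$, not necessarily complete, that passes through $y$
and meets the open set $\mathrm{pr}_2(W)$. A branch of $C$ at $y$ gives a
dominant morphism $\gamma\colon\Spec k[[t]]\to C$ sending the closed point to
$y$. The map $L\otimes_k k((t))\to L((t))$ is injective, so the $L((t))$-point
$(\eta,\gamma)$ lies over the generic point of $U\times C$. It therefore lies in
$W$, and lifts to a point of $M$ over a finite extension of $L((t))$. By
Newton--Puiseux this extension is $L((w))$ with $w^r=t$. We obtain
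$h\colon\P^1_{L((w))}\to U$ with $h(0)=\eta$ and $h(\infty)=\gamma$.

Each $h^*a_i\in L((w))(s)$ is regular at $s=\infty$, with value
$\gamma^*a_i\in wL[[w]]$. Hence, for some $d$,
\[
 h^*a_i=\frac{b_{i0}+b_{i1}s^{-1}+\dots+b_{id}s^{-d}}
             {1+c_{i1}s^{-1}+\dots+c_{id}s^{-d}},
 \qquad b_{ij},c_{ij}\in L((w)),\quad b_{i0}\in wL[[w]].
\]
Replace $h(s)$ by $h(s/w^N)$. This keeps $h(0)=\eta$ and multiplies $b_{ij}$ and
$c_{ij}$ by $w^{Nj}$. For large $N$ they all lie in $wL[[w]]$. Multiplying
numerator and denominator by $s^d$ gives \eqref{eq:y}.

\subsection*{Step 2. Removing the positive powers of $w$}
Since $h(0)=\eta$, for every $a\in F$ the function $h^*a$ is regular at $s=0$,
with value $a$. Expanding in powers of $s$ gives a homomorphism
$h^*\colon F\to R$ with $h^*a\equiv a\pmod s$. Call a $k$-algebra endomorphism
$\sigma$ of $R$ \emph{admissible} if
\[
 \sigma(w)=w,\qquad\sigma(s)=s,\qquad\sigma(R_+)\subset R_+,\qquad
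 \sigma\equiv\mathrm{id}\pmod s .
\]
\emph{There is an admissible $\sigma$ such that $\sigma(h^*a)\in R_-$ for all
$a\in F$.}

We construct $\sigma$ order by order, starting from $\sigma_0=\mathrm{id}$. Let
$j\ge1$, and suppose we have an admissible $\sigma_{j-1}$ such that, for all
$a\in F$,
\[
 \sigma_{j-1}(h^*a)=a+\phi_1(a)s+\phi_2(a)s^2+\cdots
 \qquad\text{with }\phi_i(a)\in L[w^{-1}]\text{ for }0<i<j .
\]
Since $\sigma_{j-1}\circ h^*$ is multiplicative,
\[
 \phi_j(ab)=a\,\phi_j(b)+b\,\phi_j(a)+\sum_{0<i<j}\phi_i(a)\phi_{j-i}(b),
\]
and the last sum has no positive powers of $w$. For $\ell\ge1$ let
$\delta_\ell(a)$ be the coefficient of $w^\ell$ in $\phi_j(a)$. The formula
shows that $\delta_\ell\colon F\to L$ is a $k$-derivation. It extends to a
derivation of $L$, because $L/F$ is separable algebraic. Let it act on $R$
coefficient by coefficient, and put
\[
 D=\sum_{\ell\ge1}w^\ell\delta_\ell .
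\]
The sum converges $w$-adically on the coefficient of each power of $s$. So $D$ is
a $k$-derivation of $R$ that kills $w$ and $s$ and preserves $R_+$. Therefore
$\exp(-s^jD)$, which converges $s$-adically, is an admissible endomorphism. Put
$\sigma_j=\exp(-s^jD)\circ\sigma_{j-1}$. Then $\sigma_j$ is admissible, and
\[
 \sigma_j(h^*a)\equiv\sigma_{j-1}(h^*a)-s^j\sum_{\ell\ge1}\delta_\ell(a)w^\ell
 \pmod{s^{j+1}} .
\]
This removes the positive powers of $w$ from the coefficient of $s^j$ and leaves
the earlier coefficients unchanged, which completes the induction. Since
$\sigma_j\equiv\sigma_{j-1}\pmod{s^j}$, the $s$-adic limit $\sigma=\lim\sigma_j$
exists. It is admissible and has the required property.

From now on write $\psi=\sigma\circ h^*\colon F\to R_-$.

\subsection*{Step 3. Rationality in $w$}
\emph{We have $\psi(F)\subset K(w)$.}

Let $a\in F$. Since $h^*a$ is regular at $s=0$, we can write $h^*a=p/q$ with
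$p,q\in L[[w]][s]$ and $s\nmid q$. Then $\sigma(q)\psi(a)=\sigma(p)$, where
$\sigma(p),\sigma(q)\in R_+$ and $s\nmid\sigma(q)$. By Weierstrass preparation,
$\sigma(q)$ is a unit of $R_+$ times a monic polynomial $Q\in L[[s]][w]$. Thus
$Q\psi(a)\in R_+$, so $Q\psi(a)$ has no negative powers of $w$. It has no powers
of $w$ above $\deg Q$ either, because $\psi(a)\in R_-$. Hence
$Q\psi(a)\in L[[s]][w]$, and so $\psi(a)\in K(w)$.

\subsection*{Step 4. A rational curve with coordinate $w$}
\emph{The rational map $f\colon\P^1_K\dashrightarrow U$ given by
$\psi\colon F\to K(w)$ is a morphism. It sends $0$ to $y$, and $\infty$ to the
generic point of $U$.}

Represent a closed point of $\P^1_K$ by $\alpha\in\overline K\cup\{\infty\}$. To
see that $f$ is defined at $\alpha$, it suffices to find a nonempty affine open
$\Spec B\subset U$ such that $\psi(a)$ is regular at $\alpha$ for all $a\in B$.

Give $\overline K$ the $s$-adic absolute value, and put $|\infty|=\infty$. Finite
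extensions of $K$ are complete. So the substitution $w=\alpha$ defines a
homomorphism $R_+\to\overline K$ if $|\alpha|<1$, and the substitution
$w^{-1}=\alpha^{-1}$ defines a homomorphism $R_-\to\overline K$ if
$|\alpha|\ge1$. These substitutions are compatible with rational functions:
\begin{itemize}
\item[$(*)$] Suppose $\rho\in K(w)$ equals $p/q$, where $p,q$ lie in the relevant
ring $R_\pm$ and $q(\alpha)\ne0$. Then $\rho$ is regular at $\alpha$, with value
$p(\alpha)/q(\alpha)$.
\end{itemize}
Indeed, write $\rho=P/Q$, where $P,Q$ are polynomials in $w$ (respectively
$w^{-1}$) over $L[[s]]$ that are coprime over $K$. Then
$q(\alpha)P(\alpha)=p(\alpha)Q(\alpha)$. If $Q(\alpha)$ were zero then so would
$P(\alpha)$ be, contradicting coprimality. This proves $(*)$.

\smallskip
\emph{Case $|\alpha|\ge1$.} Since $\psi(F)\subset R_-$, every element of $\psi(F)$
is regular at $\alpha$ by $(*)$. So $f$ is defined at $\alpha$ and sends it to the
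generic point of $U$.

\smallskip
\emph{Case $\alpha=0$.} By \eqref{eq:y} and admissibility,
$\psi(a_i)=\sigma(p_i)/\sigma(q_i)$ with $\sigma(p_i)\in wR_+$ and
$\sigma(q_i)\in s^d+wR_+$. Since $s^d\neq0$ in $K$, $(*)$ shows that every
$\psi(a_i)$ is regular and vanishes at $w=0$. So $f$ is defined at $0$, and
$f(0)=y$.

\smallskip
\emph{Case $0<|\alpha|<1$.} The homomorphism $L[[w]][s]\to\overline K$,
$q\mapsto\sigma(q)(\alpha)$, sends $w$ to $\alpha\ne0$. It therefore extends to
$L((w))[s]$. The kernel $\mathfrak p$ of the extension is a point, possibly the
generic one, of $\A^1_{L((w))}$. Since $h$ is a morphism to $U$, we can choose an
affine open $\Spec B\subset U$ containing $h(\mathfrak p)$. For $a\in B$ we then
have $h^*a=p/q$ with $p,q\in L[[w]][s]$ and $q\notin\mathfrak p$. Thus
$\psi(a)=\sigma(p)/\sigma(q)$ with $\sigma(q)(\alpha)\ne0$, and $\psi(a)$ is
regular at $\alpha$ by $(*)$. So $f$ is defined at $\alpha$.

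\subsection*{Step 5. A very free curve through $y$}
The morphism $f$ is defined over a finitely generated $k$-subalgebra of $K$. So it
comes from a morphism $\Phi\colon Z\times\P^1\to U$, where $Z$ is a variety and
$\Spec K\to Z$ is dominant. By Step 4, $\Phi(Z\times\{0\})=\{y\}$ and
$\Phi(\cdot,\infty)\colon Z\to U$ is dominant. By generic smoothness there is a
smooth point $z\in Z(k)$ at which the differential of $\Phi(\cdot,\infty)$ is
surjective.

Let $g=\Phi(z,\cdot)\colon\P^1\to U$, so that $g(0)=y$. Differentiating $\Phi$
along the tangent vectors to $Z$ at $z$ gives global sections of $g^*T_U$ that
vanish at $0$ and span the fibre at $\infty$. Write
$g^*T_U=\bigoplus_i\cO(m_i)$. Each summand then has a section that vanishes at $0$
but not at $\infty$, so $m_i\ge1$. Hence $g$ is a very free curve in $U$ through
$y$. This proves Theorem~\ref{B}. \qed

\section{Two further consequences}

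Xu also proved that if a projective surface has at worst Du Val singularities and
its smooth locus is rationally connected, then that locus is strongly rationally
connected \cite[Theorem 1.5]{Xu}. This is a special case of Theorem~\ref{B}, which
needs no hypothesis on the singularities or the dimension.

A recent preprint of Zheng Xu \cite[Corollary 1.2]{ZX} shows that the smooth locus
of a complex klt Fano variety of any dimension is rationally connected. Given that
result, Theorem~\ref{B} shows that these smooth loci are strongly rationally
connected as well. The proofs of Theorems \ref{A} and \ref{B} do not depend
on \cite{ZX}.

\end{document}
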